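# KPZ universality near the axis beyond the exponent 3/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quenched log-probabilities of a planar random walk in random environment, in an $n\times n^a$ window along an axis, converge to the directed landscape for every $a<3/5$, provided the logarithms of the jump probabilities have four moments. The previous range was $a<3/7$, even with all moments. With $p\in(2,4]$ moments we obtain $a<3(p-2)/(3p-2)$ in place of $a<3(p-2)/(7p)$. The proof also passes the exponent $3/7$ for directed polymers and last passage percolation with general weights.

## 1. Introduction

Let $(\xi_z,\eta_z)_{z\in\mathbb Z^2}$ be i.i.d. copies of a pair $(\xi,\eta)$, whose components may be dependent. An up-right path collects $\xi_z$ when it steps right from $z$, and $\eta_z$ when it steps up. Fix $\beta\in(0,\infty]$ and put $x\oplus y=\beta^{-1}\log(e^{\beta x}+e^{\beta y})$, meaning $\max(x,y)$ if $\beta=\infty$.

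Let $F(u,v)$ be the $\oplus$-sum of the weights of all up-right paths from $u$ to $v$, and write $F(N,K)=F(0,(N,K))$. The function $F$ is superadditive. There are two main examples.

* **Random walk in an i.i.d. elliptic environment $\omega$ (RWRE).** Take $\beta=1$, $\xi_z=\log\omega(z,e_1)$ and $\eta_z=\log\omega(z,e_2)$. Then $F(u,v)=\log P_{u,\omega}(X_{|v-u|_1}=v)$.
* **Directed polymers and last passage percolation (LPP).** Take $\xi=\eta$, with $\beta<\infty$ and $\beta=\infty$ respectively.

### Previous results

Let $k=n^a$. For LPP with $p>2$ moments, Bodineau and Martin [BM] proved Tracy–Widom fluctuations when $a<\frac37(1-\frac2p)$; see also [BS, Su]. Auffinger, Baik and Corwin [ABC] treated polymers for $a<3/14$.

In the range of [BM], McKeown and Zhang [MZ] proved convergence of LPP to the directed landscape $\mathcal L$, in the hypograph sense for $p>2$ and locally uniformly for $p>5$. Groisman, Ramírez, Saglietti and Zaninovich [GRSZ] obtained the same statement for RWRE. To my knowledge, exponents $a\ge3/7$ have been reached only for exactly solvable laws.

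The threshold $3/7$ is where an error of order one per row becomes comparable to the fluctuation scale $n^{1/2}k^{-1/6}$. Strong approximation by Brownian motion makes such an error.

### New result

Let $\mu=\mathbb E\xi$ and $\sigma^2=\operatorname{Var}\xi>0$. Assume that for some $p\in(2,4]$,
$$\mathbb E\big[|\xi|^p+|\eta|^p+\xi_+^8+\eta_+^8\big]<\infty. \tag{H}$$
For RWRE the positive parts vanish, so (H) asks only for $p$ moments of $\log\omega(0,e_1)$ and $\log\omega(0,e_2)$. The statement in [GRSZ] lists only the first of these conditions, but its comparison with LPP uses both.

If $p\le3$, set $\gamma=0$. If $p>3$, define the two-row chain
$$Y_0=0,\qquad Y_{t+1}=(Y_t\oplus\eta_{(t,0)})+\xi_{(t,1)}-\xi_{(t,0)},$$
and set
$$\gamma_0=\lim_{N\to\infty}\frac{\sqrt\pi\,(\mathbb EY_N^2-2\sigma^2N)}{4\sigma\sqrt N},\qquad \gamma=\gamma_0+\frac{\mathbb E(\xi-\mu)^3}{2\sigma^2}.$$
Lemma 3 shows that the limit exists.

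Let $(x,t)_n=(\lfloor nt+2xnk^{-1/3}\rfloor,\lfloor kt\rfloor)$. On $\mathbb R^4_\uparrow=\{(x,t;y,t'):t<t'\}$, writing $(N,K)=(y,t')_n-(x,t)_n$, define
$$\mathcal L_n(x,t;y,t')=\frac{F((x,t)_n,(y,t')_n)-\mu N-\gamma K-\sigma\big(N\sqrt{k/n}+K\sqrt{n/k}\big)}{\sigma n^{1/2}k^{-1/6}}.$$

**Theorem 1.** *Assume* (H) *and*
$$0<a<\frac{3(p-2)}{3p-2}.$$
*Then $\mathcal L_n\to\mathcal L$ in law, both in finite-dimensional distributions and in the hypograph sense on $\mathbb R^4_\uparrow$. If moreover $a<3(p-2)/(p+6)$, the convergence is locally uniform. In particular, for $p=4$ it is locally uniform for every $a<3/5$.*

Hypograph convergence $f_n\to f$ means that $\limsup f_n(u_n)\le f(u)$ whenever $u_n\to u$, and that $f_n(u_n)\to f(u)$ for some such sequence.

**Corollary 2.** *For RWRE with $\sigma>0$ and $\mathbb E|\log\omega(0,e_i)|^4<\infty$ for $i=1,2$, and for every $0<a<3/5$,*
$$\frac{\log P_{0,\omega}\big(X_{n+\lfloor n^a\rfloor}=(n,\lfloor n^a\rfloor)\big)-\mu n-2\sigma n^{(1+a)/2}-\gamma n^a}{\sigma n^{1/2-a/6}}\ \xrightarrow{d}\ \mathrm{TW}_{\rm GUE}.$$

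| Moments (RWRE) | Previous range | Theorem 1 |
|---|---|---|
| $3$ | $a<1/7$ | $a<3/7$ |
| $4$ | $a<3/14$ | $a<3/5$ |
| all | $a<3/7$ | $a<3/5$ |

A new centering term is unavoidable for $a\ge3/7$. Indeed, adding a constant to $\eta$ shifts $F(n,k)$ by a multiple of $k$ without changing $\mu$ or $\sigma$. As a check, exponential LPP has $\gamma_0=0$ and $\gamma=1$, in agreement with its exact shape $(\sqrt n+\sqrt k)^2$. We do not claim that our range of $a$ is optimal.

### Method

We replace blocks of about $n/k$ columns by solvable blocks, one at a time. Each replacement involves only boundedly many rows. A few inserted exponential columns, which commute with the solvable blocks, make the test function smooth. A two-row corrector then reduces the error per block to about $(n/k)^{(3-p)/2}$.

Lindeberg's method was used for thin LPP in [Su], and block replacement near maximizers appears in [DZ]. The constant $\gamma_0$ is in the spirit of Siegmund's corrected diffusion approximation [Si]. The use of lower tails to obtain uniform convergence follows [DV].

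## 2. Conventions and cited results

Lowering $p$ slightly, we assume $p\notin\{3,4\}$. An affine change of weights, which rescales $\beta$, gives $\mu=0$ and $\sigma=1$. Put $\kappa=\mathbb E\xi^3$ if $p>3$, and $\kappa=0$ otherwise. Set
$$m=n/k,\qquad s=\sqrt m\,k^{1/3},\qquad \theta=n^\varepsilon,\qquad \tau=\lfloor m\theta^{-8}\rfloor,\qquad b=\sqrt\tau .$$
The bound on $a$ says exactly that $nm^{(1-p)/2}/s$ is a negative power of $n$. Since also $a<3/5$, we can fix $\varepsilon>0$ so small that, for large $n$,
$$\theta\le b,\qquad \theta^2\big(nb^{1-p}+k/\sqrt m+\sqrt m+k^{2/3}\big)\le s,\qquad nkb^{-8}\to0. \tag{1}$$

Constants $C,c>0$ do not depend on $n$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$. We write $U=O_\prec(V)$ if $|U|\le n^\delta V$ w.o.p. for every $\delta>0$. These bounds are uniform in the parameters, so they survive polynomial union bounds.

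We write $U\lesssim_eV$ if, for every $D$ and all large $n$,
$$\mathbb P(U>z+e)\le\mathbb P(V>z)+n^{-D}\quad\text{for all }z.$$
We write $U\simeq_eV$ if this holds in both directions.

A *strip* is a random array $\mathsf K(i,j)$, $i\le j$, of passage values between rows. Set
$$(x\mathsf K)_j=\max_{i\le j}[x_i+\mathsf K(i,j)],\qquad(\mathsf Kg)_i=\max_{j\ge i}[\mathsf K(i,j)+g_j],\qquad\langle x,g\rangle=\max_j[x_j+g_j].$$
Products and powers are max-plus compositions of independent strips. We use two solvable strips.

* The exponential column is $\mathsf Q_\lambda(i,j)=\lambda(E_i+\dots+E_j)$, with $E_i$ independent standard exponentials.
* $\mathsf W_V(i,j)$ is the Brownian last passage value from $(0,i)$ to $(V,j)$.

On finitely many rows, Donsker's theorem shows that $\mathsf W_V$ is the weak limit of $\mathsf Q_\lambda^M-M\lambda$ as $M\to\infty$ with $M\lambda^2=V$. In (F1) and (F2) there are finitely many rows, and the Brownian cases follow from this limit.

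**(F1) Interchangeability [W].** For fixed $x$, the law of $x\mathsf K_1\cdots\mathsf K_l$ does not depend on the order of the factors, if each is some $\mathsf Q_\lambda$ or $\mathsf W_V$.

**(F2) Burke's theorem [Bu].** If the gaps $(g_i-g_{i+1})_i$ stochastically dominate i.i.d. exponentials of mean $\lambda'$, then so do the gaps of $\mathsf W_Vg$, and those of $\mathsf Q_\lambda g$ for $\lambda<\lambda'$. Indeed, $\mathsf Q_\lambda g$ lists the departures of an initially empty queue with arrivals $g$. Interdeparture times increase with the interarrival times and decrease with the initial workload. They therefore dominate those of the stationary M/M/1 queue.

**(F3) Transition density ([J2], in the exponential limit).** Let $\mathcal C=\{x_1\le\dots\le x_d\}$. Let $\psi$ be the Gamma$(r)$ density, $r>d$. Let $\psi^{(l)}$ be its $l$-th derivative, or its iterated integral from $-\infty$ if $l<0$. For $x\in\mathcal C$, the vector $x\mathsf Q_1^r$ has density $\det[\psi^{(j-i)}(z_j-x_i)]_{i,j}$ on $\mathcal C$.

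**(F4) Tails.** By the random matrix identities of [Ba, J1] and the bounds of [LR],
$$\mathbb P\big(|\mathsf W_V(0,l)-2\sqrt{Vl}|>z\sqrt V(l+1)^{-1/6}\big)\le Ce^{-cz}.$$
Also, for polynomially bounded $M\ge1$ and $l\ge0$,
$$\mathsf Q_1^M(0,l)=(\sqrt M+\sqrt l)^2+O_\prec\big(\sqrt M(l+1)^{-1/6}+\sqrt{l+1}\big).$$

**(F5) Brownian limit [DOV].** For Brownian LPP, denoted $F^{\rm B}$, the field $\mathcal L_n$ with $\mu=\gamma=0$ and $\sigma=1$ converges to $\mathcal L$ locally uniformly in law.

**(F6) Characterization [DZ, Theorem 1.3].** Let $\mathcal K_{t,t'}$, for rational $t\le t'$, be random operators from finite rational combinations of narrow wedges to the state space of the KPZ fixed point. Suppose that:

* $\mathcal K_{t,t'}f$ has the law of the KPZ fixed point started from $f$, at time $t'-t$;
* operators on disjoint closed intervals are independent;
* the operators commute with adding constants;
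* $g\le\mathcal K_{t,t'}f$ implies $\mathcal K_{t',t''}g\le\mathcal K_{t,t''}f$.

Then $\mathcal K_{t,t'}f(y)=\max_x[f(x)+\mathcal L(x,t;y,t')]$ for a directed landscape $\mathcal L$.

Finally, put $\ell(t)=0\oplus(-t)$. This function is nonnegative, nonincreasing and 1-Lipschitz, and $\ell(t)\le Ce^{-ct}$ for $t\ge0$.

## 3. The two-row corrector

In this section $3<p<4$. Let $\xi^\circ$ be a copy of $\xi$ independent of $(\xi,\eta)$. Put
$$\zeta=\xi^\circ-\xi,\qquad \hat y=(y\oplus\eta)+\zeta=y+\ell(y-\eta)+\zeta.$$
The variable $\zeta$ is symmetric with variance 2.

**Lemma 3.** *The limit $\gamma_0$ exists, and adding a constant to $\eta$ adds the same constant to $\gamma_0$. If $\gamma_0=0$, there is a locally Lipschitz function $w(y)=y^2+\chi(y)$ with $\mathbb Ew(\hat y)=w(y)+2$ such that, writing $\chi_0(y)=\chi(y_+)$:*

* (a) $|\chi'(y)|\le C(1+y_-)$ *a.e.;*
* (b) $|\chi_0(y)|\le C(1+|y|)^{4-p}$;
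* (c) $|\mathbb E[\xi\chi_0(y+\zeta)]|+|\mathbb E[\xi^\circ\chi_0(y+\zeta)]|\le C(1+|y|)^{3-p+\varepsilon}$.

**Proof.** *Step 1: a gradient bound.* Start the chain at $y$. Let $S_N=\sum_{t<N}\zeta_t$, $X_N=y+S_N$ and $M_N=\bigoplus_{t<N}(\eta_t-S_t)$. Then
$$Y_N=S_N+(y\oplus M_N)=X_N+\ell(y-M_N).$$
Put $f_N(y)=\mathbb EY_N^2$. We claim that, uniformly in $N$,
$$|f_N'(y)-2y|\le C(1+y_-). \tag{2}$$

Let $\Lambda$ be an independent logistic variable of scale $1/\beta$, with $\Lambda=0$ if $\beta=\infty$. Let $T=\min\{N:M_N+\Lambda\ge y\}$. Then $J_N:=\partial_yY_N$ equals $\mathbb P(T>N\mid\text{weights})$. The function $\ell(t)\mathbb P(\Lambda<t)$ is bounded, so optional stopping gives
$$\tfrac12f_N'(y)=\mathbb E[X_N;T>N]+O(1)=y-\mathbb E[X_T;T\le N]+O(1).$$
It suffices to show $\mathbb E|X_T|\le C(1+y_-)$.

Choose $A$ with $\mathbb P(\eta\ge-A)\ge1/2$, and condition on $\lambda=\Lambda-A$. Whenever $t<T$ and $X_t\le\lambda$, we have $T=t+1$ with conditional probability at least $1/2$. So the expected number of such $t$ is at most 2.

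Starting in $[\lambda+i,\lambda+i+1]$, $i\ge0$, the walk reaches $(-\infty,\lambda]$ within $(1+i)^2$ steps with probability at least $c$. During those steps it visits the interval at most $C(1+i)$ times on average, by the concentration function bound. Hence the expected number of visits to this interval before $T$ is at most $C(1+i)$.

For the negative part of $X_T$, use
$$(\lambda-X_T)_+\le(\lambda-y)_++\sum_{t<T}\big(|\zeta_t|-(X_t-\lambda)_+\big)_+.$$
The sum has mean at most $C+C\sum_i(1+i)\mathbb E(|\zeta|-i)_+<\infty$.

For the positive part, $Y_t\ge X_t$ and the chain rule give $J_t-J_{t+1}\le J_te^{-c(X_t-\eta_t)_+}$. Therefore
$$\mathbb E(X_T)_+\le C\,\mathbb E\sum_{t<T}(1+(X_t)_+)^{1-p}\le C\,\mathbb E(1+\lambda^2),$$
because $p>3$. This proves (2).

*Step 2: construction.* The formula for $Y_N$ shows that $Y_N/\sqrt N$ is bounded in $L^p$ and converges in law to $|\mathcal N(0,2)|$. In particular $f_N(y)/N\to2$. The averages $w_N=N^{-1}\sum_{t<N}(f_t-f_t(0))$ satisfy
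$$\mathbb Ew_N(\hat y)=w_N(y)+(f_N(y)-y^2)/N.$$
By (2), Arzelà–Ascoli and dominated convergence, a subsequential limit $w$ satisfies $\mathbb Ew(\hat y)=w(y)+2$ and (a).

*Step 3: asymptotics.* The function $\chi_0$ is Lipschitz. Let $R(y)=\mathbb E\chi_0(y+\zeta)-\chi_0(y)$. For $y\ge0$, the equation for $w$ gives
$$R(y)=\mathbb E[\chi_0(y+\zeta)-\chi(\hat y)]-\mathbb E[\hat y^2-(y+\zeta)^2].$$
This is $O(\mathbb E[Z^2e^{-cy/Z}])$, where $Z=1+|\zeta|+|\eta|$. For $y<0$ we have $|R(y)|\le C\mathbb E(\zeta-|y|)_+$. Thus $|R(y)|\le C(1+|y|)^{2-p}$ on $\mathbb R$.

The kernel $K(t)=\mathbb E(\zeta-|t|)_+$ has integral 1 and a finite first moment. Its second distributional derivative is $\operatorname{Law}(\zeta)-\delta_0$. Hence $\chi_0*K=\chi_0+O(1)$ and $(\chi_0*K)''=R$. Integrating twice gives a constant $\gamma_0$ with
$$\chi_0(y)=-2\gamma_0y_++O\big((1+|y|)^{4-p}\big).$$

Now $\mathbb Ew(Y_N)=w(y)+2N$ and $\mathbb E(Y_N)_+\sim2\sqrt{N/\pi}$. Also $(Y_N)_-$ is bounded in $L^2$, since $\hat y\ge\eta+\zeta$. Therefore
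$$\mathbb EY_N^2-2N=4\gamma_0\sqrt{N/\pi}+o(\sqrt N)$$
for every starting point. This identifies $\gamma_0$. Shifting $\eta$ and $y$ by a constant shifts $Y_N$ by that constant, which gives the shift rule. When $\gamma_0=0$ we obtain (b).

*Step 4: proof of (c).* We may assume $|y|\ge1$. Let $\Sigma_t=\sum_{i<t}\xi_i$ and $\Gamma_t=\mathbb E[\xi_0\chi_0(y+S_t)]$. By exchangeability,
$$\Gamma_t=t^{-1}\mathbb E[\Sigma_t\chi_0(y+S_t)],\qquad\Gamma_{t+1}-\Gamma_t=t^{-1}\mathbb E[\Sigma_tR(y+S_t)].$$
Take $N=\lceil|y|^{2-2\varepsilon}\rceil$. By (b), $|\Gamma_N|\le CN^{-1/2}|y|^{4-p}\le C|y|^{3-p+\varepsilon}$.

For $t\le N$ and $z\ge|y|/2$, the Fuk–Nagaev inequality gives
$$\mathbb P(|S_t|\vee|\Sigma_t|>z)\le Ctz^{-p}+Ce^{-cz^2/t}\le Ctz^{-p}.$$
Splitting according to whether $|S_t|\le|y|/2$, we get
$$|\Gamma_{t+1}-\Gamma_t|\le Ct^{-1/2}|y|^{2-p}+C|y|^{1-p}.$$
The sum over $t<N$ is $O(|y|^{3-p})$. This bounds $\Gamma_1$. The proof for $\xi^\circ$ is identical. ∎

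From now on, if $p>3$, we subtract $\gamma_0$ from $\eta$. This leaves $\mathcal L_n$ unchanged. In all cases we then have $\gamma=\kappa/2$.

## 4. Smoothing by exponential columns

Fix $d$ and $r\ge2d+6$, and let $\mathsf S=\mathsf Q_b^r$. For $x\in\mathbb R^d$ write
$$x_j^*=\max_{i\le j}x_i,\qquad y_j=y_j(x)=x_j-x_{j-1}.$$
Note that $x\mathsf S=x^*\mathsf S$.

Call $u\in C^{d+4}(\mathbb R^d)$ *regular* if $\partial_ju$ is antisymmetric in $(x_{j-1},x_j)$ for each $j\ge2$, and
$$|\nabla^lu(x)|\le Cb^{1-l}(1+|x-x^*|/b)^C,\qquad1\le l\le d+4. \tag{3}$$
In particular, $\partial_ju=0$ on $\{y_j=0\}$. Regularity is preserved by convolution with an exchangeable random vector whose $L^l$ norms are all $O(b)$.

**Lemma 4.**

(a) *If $f$ is 1-Lipschitz, there is a regular $u$ with $\mathbb Ef(x\mathsf S)=u(x^*)$. The constants do not depend on $f$.*

(b) *If $u$ is regular and $x\in\mathcal C$, then*
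$$\mathbb Eu(x\mathsf Q_\lambda)=\mathbb Eu(x+\lambda E),\qquad\mathbb Eu(x\mathsf W_V)=\mathbb Eu(x+\sqrt V\mathcal N),$$
*where $E$ and $\mathcal N$ have i.i.d. standard exponential and Gaussian coordinates.*

**Proof.** (a) By scaling take $b=1$. For every $x\in\mathbb R^d$ define
$$u(x)=\int_{\mathcal C}f(z)\det[\psi^{(j-i)}(z_j-x_i)]\,dz.$$
By (F3) this has the required values on $\mathcal C$. Differentiating row $i$ gives minus row $i-1$ evaluated at $x_i$. This proves antisymmetry.

Integrating the determinant over $z_d\ge z_{d-1}$ replaces its last column by $(0,\dots,0,1)^T$ minus the previous column. By induction, its integral over $\mathcal C$ is 1 for every $x$. So after differentiating in $x$ we may replace $f(z)$ by $f(z)-f(x^*)$.

Consider a nonzero term, with permutation $\pi$, in a derivative of the determinant. It requires $z_{\pi(i)}\ge x_i$ for all $i$. Fix $l$.

* Some $i\ge l$ has $\pi(i)\le l$. Hence $z_l\ge x_l^*-|x-x^*|$.
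* Some $i\le l$ has $\pi(i)\ge l$. The corresponding factor is at most $Ce^{-(z_l-x_l^*)_+/2}$.

Moreover, the factor in any row $i$ is at most $C(1+|z_i-x_i|)^d$. Choose $l$ to maximize $z_l-x_l^*$ and integrate. This gives (3).

(b) Let $v(x)=\mathbb Eu(x+\lambda E)$ and $v_j=\prod_{i\le j}(1-\lambda\partial_i)v$, so that $v_d=u$. The vector $z=x\mathsf Q_\lambda$ satisfies $z_j=(x_j\vee z_{j-1})+\lambda E_j$, with $z_0=-\infty$. Put
$$V_j=v_j(z_1,\dots,z_j,x_{j+1}\vee z_j,\dots,x_d\vee z_j),$$
$$h(t)=v_{j-1}(z_1,\dots,z_{j-1},t,x_{j+1}\vee t,\dots,x_d\vee t).$$
If $i>j$ and $x_i<t$, arguments $i-1$ and $i$ coincide, so $\partial_iv_{j-1}=0$ there. Hence $h'=\partial_jv_{j-1}$ and $V_j=(h-\lambda h')(z_j)$. Averaging over $E_j$ gives $h(x_j\vee z_{j-1})=V_{j-1}$. Thus $\mathbb Eu(z)=v(x)$. The Brownian identity follows by Donsker's theorem. ∎

## 5. One block with boundedly many rows

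Let $\mathcal Z=|\xi|\vee|\eta|$. A *truncation* is a pair $(\xi',\eta')$, bounded in absolute value by $b$, that equals $(\xi,\eta)$ on $\{\mathcal Z\le b\}$. We have
$$\mathbb E[\mathcal Z^l;\mathcal Z>b]\le Cb^{l-p}\quad(0\le l\le p),\qquad\mathbb E(|\xi'|\vee|\eta'|)^l\le Cb^{(l-p)_+}. \tag{4}$$
**In Sections 5–7 the environment is i.i.d. with the law of a truncation**, and we drop the primes. The quantities $\kappa$, $w$ and $\chi$ still refer to the original law.

Let $\mathsf T$ denote $\tau$ columns of this environment, acting with $\oplus$. Explicitly, $x\mathsf T=x(\tau)$, where $x(0)=x$ and, with the weights of column $t$,
$$h_1=x_1(t),\qquad h_j=x_j(t)\oplus(h_{j-1}+\eta_{j-1}),\qquad x_j(t+1)=h_j+\xi_j. \tag{5}$$

To match third moments, let $\mathsf R$ equal $\mathsf Q_\theta-\theta$ with probability $q=|\kappa|/(2\theta^3)$, and the identity otherwise. Put $\alpha=1-\kappa/(2\theta)$ and
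$$(\mathsf A,\mathsf B)=\begin{cases}(\text{identity},\ \mathsf W_{\alpha\tau}\mathsf R^\tau),&\kappa\ge0,\\ (\mathsf R^\tau,\ \mathsf W_{\alpha\tau}),&\kappa<0.\end{cases}$$

**Proposition 5.** *For fixed $d$ and $r\ge 2d+6$, every 1-Lipschitz $f$, and every $x\in[-\infty,\infty)^d$ with $x_1$ finite,*
$$|\mathbb Ef(x\mathsf{TAS})-\mathbb Ef(x\mathsf{BS})|\le C\theta b^{3-p}.$$

**Proof.** *Step 1: interpolation.* Take $u$ from Lemma 4(a). By Lemma 4(b), $\mathsf A$ and $\mathsf B$ act on $u$ by adding $\tau$ independent copies of centered vectors $\Xi^A$ and $\Xi^B$. The Brownian contribution to one copy is $\sqrt\alpha\,\mathcal N$. The contribution of $\mathsf R$ is $\theta(E-1)$ with probability $q$, and zero otherwise. The functions
$$u_t(x)=\mathbb Eu\Big(x+\sum_{i\le t}\Xi_i^A+\sum_{t<i\le\tau}\Xi_i^B\Big)$$
are regular uniformly in $t$, by Rosenthal's inequality and $\theta\le b$. We must bound $\mathbb Eu_\tau(x(\tau)^*)-u_0(x^*)$.

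Call a point *near* $\mathcal C$ if it is within $Cb$ of $\mathcal C$. At such points,
$$|\partial_ju_t|\le C|y_j|/b,\qquad|\mathbb Eu_{t+1}(x+\xi)-u_t(x)|\le C\theta b^{1-p}. \tag{6}$$
The first bound follows by moving $x_j$ to $x_{j-1}$, which stays near $\mathcal C$.

The second expression equals $\mathbb Ev(x+\xi+\Xi^A)-\mathbb Ev(x+\Xi^B)$ for a regular $v$. By (4) and the choice of $q$ and $\alpha$, the joint moments of integer order $l<p$ of the two increments differ by $O(b^{l-p})$. Their absolute moments of order $l=\lceil p\rceil$ are $O(\theta b^{l-p})$. Taylor's formula gives the bound.

*Step 2: occupation estimates.* Induction on $j$ in (5) shows that $h$ and $x(t+1)$ differ from $x(t)^*$ by at most $C$ times one plus the largest absolute weight in column $t$.

For $t\ge1$, let $Z=Z_t$ be one plus the largest absolute weight in columns $t-1$ and $t$. Then $Z$ is independent of $x(t-1)$, and
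$$|x(t)-x(t-1)^*|\le CZ\le Cb. \tag{7}$$
Write $y_j=y_j(x(t))$ and $\zeta_j=\xi_j-\xi_{j-1}$. The pushes $L_j=h_j-x_j(t)$ satisfy $L_1=0$ and
$$0\le L_j=\ell(y_j-\eta_{j-1}-L_{j-1})\le CZe^{-c|y_j|/Z},\qquad y_j\ge-CZ.$$
With $\Theta=\sum_{j\ge2}(1+|y_j|/Z)^{-2}$, it follows that
$$L_j(|y_j|+Z)^l\le CZ^{l+1}\Theta,\qquad l=0,1,2. \tag{8}$$

We claim that, summing over $1\le t\le\tau$ and uniformly in $z\in\mathbb R$,
$$\sum_t\mathbb EL_j\le Cb,\qquad\sum_t\mathbb P(|y_j-z|\le1)\le Cb,\qquad\sum_t\mathbb E[Z^l\Theta]\le Cb\,\mathbb EZ^{l+1}. \tag{9}$$

A path uses at most $d$ rows, so Doob's inequality gives $\mathbb E|x(t)-x^*|\le Cb$ for $1\le t\le\tau+1$. Summing $x_j(t+1)-x_j(t)=\xi_j+L_j$ proves the first bound.

The increment of $y_j$ is $\zeta_j+L_j-L_{j-1}$. The function $y\mapsto\mathbb E|y+\zeta_j|-|y|$ is nonnegative, and is at least $c$ for $|y|\le c$. Telescoping $\mathbb E|y_j-z|$ and using the first bound proves the second.

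With probability at least $c$, all weights in a column are bounded by $C$. The second bound therefore gives $\sum_t\mathbb P(y_j(x(t-1)^*)\le z)\le Czb$ for $z\ge1$. By (7), we may replace $y_j$ in $\Theta$ by $y_j(x(t-1)^*)$ at the cost of a constant factor. Conditioning on $Z$ proves the third bound.

Call a term *negligible* if its expected absolute values sum over $t$ to $O(\theta b^{3-p})$. By (4) and (9), the following are negligible:
$$\theta b^{1-p}Z^2,\qquad b^{2-p}L_j,\qquad b^{-2}Z^3\Theta,\qquad\text{and, if }p<3,\quad b^{-1}Z^2\Theta. \tag{10}$$

*Step 3: the two ends.* Let $Z$ here be one plus the largest absolute weight in column 0. In that column, if $y_j(x^*)>0$, then $x_j=x_j^*$ and $0\le h_j-x_j^*\le\ell(y_j(x^*)-CZ)$. Hence $y_j(x^*)|h_j-x_j^*|\le CZ^2$. Expanding at $x^*$ and using (6) gives
$$\mathbb Eu_1(x(1))=u_0(x^*)+O(b^{-1}).$$
For any $z$, the inequality $z_j\ne z_j^*$ forces $y_j(z^*)=0$, and so $\partial_ju_\tau(z^*)=0$. Thus (7) gives
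$$\mathbb E|u_\tau(x(\tau))-u_\tau(x(\tau)^*)|\le C/b.$$

It remains to sum the increments for $1\le t<\tau$. Write $x=x(t)$, $x'=x+\xi+L$ and $u=u_{t+1}$. Let $\mathbb E_t$ denote expectation over column $t$. By (6), up to a negligible term, $\mathbb E_tu(x')-u_t(x)$ equals $\mathbb E_t\Pi$, where
$$\Pi=u(x')-u(x+\xi)=\sum_{j\ge2}L_j\int_0^1\partial_ju(x+\xi+vL)\,dv.$$
By (6) and (8), $|\Pi|\le Cb^{-1}Z^2\Theta$. This finishes the proof when $p<3$.

*Step 4: reduction to two rows when $p>3$.* Let $\pi_jx$ be $x$ with $x_j$ replaced by $x_{j-1}$. Fix a smooth $\varphi$ supported in $[-1,1]$ with $\varphi(0)=1$, and put
$$A_j^t(x)=\varphi(y_j/b)\,(\partial_j^2u_t)(\pi_jx),\qquad A_j=A_j^{t+1}.$$
Near $\mathcal C$, (3) and Taylor's formula give
$$|\nabla^lA_j|\le Cb^{-1-l}\ \ (l\le2),\qquad|A_j-A_j^t|\le Cb^{-3},\qquad|\partial_ju-y_jA_j|\le Cb^{-2}y_j^2. \tag{11}$$
There is also the key estimate
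$$|A_j|\le Cb^{-2}|y_{j-1}|\qquad(j\ge3). \tag{12}$$
Indeed, $(\partial_j+\partial_{j-1})\partial_ju=0$ on $\{y_j=0\}$, and $\partial_j\partial_{j-1}u=0$ on $\{y_{j-1}=0\}$. So $\partial_j^2u=0$ where both gaps vanish, and (12) follows from (3).

By (8) and (11),
$$\Pi=\sum_jA_j(x)L_j\big(y_j+\zeta_j+\tfrac12(L_j-L_{j-1})\big)+O(b^{-2}Z^3\Theta).$$
Let $\ell_j=\ell(y_j-\eta_{j-1})$. Then $0\le L_j-\ell_j\le L_j\wedge L_{j-1}$. Replace $L_j$ by $\ell_j$ and $L_{j-1}$ by zero in the $j$-th summand. For $j=2$ this changes nothing. For $j\ge3$, by (12) and (8), the cost is at most
$$Cb^{-2}|y_{j-1}|(|y_j|+Z)(L_j\wedge L_{j-1})\le Cb^{-2}Z^3\Theta.$$
Therefore, with $\hat y_j=y_j+\ell_j+\zeta_j$,
$$\Pi=\tfrac12\sum_jA_j(x)\big[\hat y_j^2-(y_j+\zeta_j)^2\big]+\text{negligible}. \tag{13}$$

*Step 5: the corrector.* Let $\Psi_t(x)=\frac12\sum_jA_j^t(x)\chi(y_j)$. By Lemma 3, $\mathbb E|\Psi_t(x(t))|\le Cb^{3-p}$. So it suffices to show that the conditional increments of $u_t+\Psi_t$ are negligible.

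With $y_j'=y_j(x')$, the increment of $A_j^t\chi(y_j)$ is
$$\begin{aligned}&A_j(x)[\chi(\hat y_j)-\chi(y_j)]+A_j(x)[\chi(y_j')-\chi(\hat y_j)]\\&\qquad+[A_j(x')-A_j(x)]\chi(y_j')+[A_j-A_j^t](x)\chi(y_j).\end{aligned}$$
All four terms vanish unless $|y_j|\le Cb$, which we now assume.

Half of the first term, added to the $j$-th term of (13), is
$$\tfrac12A_j(x)\big[w(\hat y_j)-w(y_j)-2y_j\zeta_j-\zeta_j^2\big].$$
Its conditional mean is zero for the original law. By (4), it is $O(b^{1-p})$ for the truncation.

For the second term, $|y_j'-\hat y_j|\le L_{j-1}$, and both points are at least $-CZ$. Lemma 3(a), (12) and (8) bound this term by $Cb^{-2}Z^3\Theta$. The fourth term is $O(b^{-3}(b^{4-p}+Z^2))$. Both are negligible.

For the third term, note that $y_j'<0$ implies $|y_j|\le CZ$ and hence $\Theta\ge c$. Thus
$$\chi(y_j')=\chi_0(y_j+\zeta_j)+O(Z^2\Theta),\qquad|\chi_0(y_j+\zeta_j)|\le Cb^{4-p}.$$
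The difference $A_j(x')-A_j(x)$ is $O(b^{-2}Z)$, and it equals $\nabla A_j(x)\cdot\xi+O(b^{-2}|L|+b^{-3}Z^2)$. By (10), only
$$\sum_i\partial_iA_j(x)\,\mathbb E_t[\xi_i\chi_0(y_j+\zeta_j)]$$
remains. Passing to the original law changes each expectation by $O(b^{5-2p})$, which contributes a negligible amount. Under that law, the terms with $i\notin\{j-1,j\}$ vanish. By Lemma 3(c) and (9), the others contribute in total at most
$$Cb^{-2}\cdot b\sum_{|l|\le Cb}(1+|l|)^{3-p+\varepsilon}\le C\theta b^{3-p}.$$
This completes the proof. ∎

## 6. Comparison with Brownian LPP

Put $\Delta=\theta^{1/4}sk^{-2/3}$. By (1), $\Delta=o(\sqrt m)$.

**Proposition 6.** *Let $N\le Cn$ and $c\sqrt m\le\rho\le C\sqrt m$. Suppose $|g_j-g_{j+1}-\rho|\le\Delta$ for all $j\in\mathbb Z$. Suppose $x\not\equiv-\infty$ equals $-\infty$ outside $[-n,n]$. Then*
$$\max_{i\le j}\big[x_i+F((0,i),(N,j))+g_j\big]\ \simeq_{s\theta^{-1/4}}\ \langle x\mathsf W_N,g\rangle+\frac{\kappa N}{2\rho^2}.$$

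**Proof.** *Step 1: reductions.* For each starting row $i$, the passage values used below are w.o.p. at most $n^2+\rho(j-i)/4$ for all $j\ge i$, and at least $-n^2$ for $j=i$. This follows from boundedness of the truncated weights, from (F4), and from a Chernoff bound over paths for the exponential columns. Paths climbing more than $n^3$ rows therefore never matter. We may pass freely between $\mathbb Z$ and the row set $[-n,n+n^3]$.

Fix $D$. We will choose $d_0$ depending on $D$ and $\varepsilon$, and take $r=2d_0^2+6$. Bernstein's inequality gives the following *row bound* w.o.p. In $\mathsf{TAS}$ and in $\mathsf{BS}$, each row contributes at most $b\theta$ in absolute value to any path, including an allowance $\beta^{-1}\log(\tau+1)$ for the choice of exit column.

The gaps of $g$ are at least $cb\theta^4$. So a final incomplete block, including the last column, changes the left side by $O(b\theta)$. The same holds on the Brownian side. Exchanging $\max$ and $\oplus$ over rows costs $O(\log n)$. We may thus assume $N=\nu\tau$ and study $\langle x\mathsf T^\nu,g\rangle$.

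Let $\mathsf U=\mathsf Q_{b\theta^3}$ and
$$H_l=\langle x\mathsf T^l\mathsf{SU}\mathsf A^l\mathsf B^{\nu-l},g\rangle,\qquad0\le l\le\nu.$$
Fix $l<\nu$. Put $X=x\mathsf T^l$ and $G=\mathsf UG'$, where $G'=\mathsf A^l\mathsf B^{\nu-l-1}g$. By (F1),
$$H_{l+1}\overset d=\langle X\mathsf{TAS},G\rangle,\qquad H_l\overset d=\langle X\mathsf{BS},G\rangle. \tag{14}$$

*Step 2: few rows matter.* Let $M=\langle X,G\rangle$ and $J_0=\{i:X_i+G_i\ge M-b\theta^2\}$. We claim that for $d_0$ large, with probability $1-O(n^{-D})$,
$$G_i-G_{i+d_0}\ge b\theta^2\ \text{ for all }i,\qquad|J_0|\le d_0. \tag{15}$$

Independent exponentials of mean $2b\theta^3$ are w.o.p. all smaller than the gaps of $g$. By (F2), up to an event of superpolynomially small probability, the gaps of $G$ dominate such exponentials. The first assertion therefore fails with probability at most $Cn^3\theta^{-d_0}+O(n^{-D})$.

For the second, condition on $X$ and $G'$. Reveal $G_i=(G_i'\vee G_{i+1})+b\theta^3E_i$ in decreasing order of $i$. Fix a level $z$. Given the past and $X_i+G_i\ge z$, memorylessness bounds the probability of $X_i+G_i\le z+2b\theta^2$ by $2/\theta$. Hence, with probability at most $(2/\theta)^{d_0}$, at least $d_0$ values reach $z$ while none exceeds $z+2b\theta^2$.

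If $|J_0|\ge d_0$, this event occurs for some $z\in b\theta^2\mathbb Z$ within $2b\theta^2$ of $M$. Since $0\le M-\langle X,G'\rangle\le b\theta^3\sum_iE_i$, w.o.p. only $n^4$ levels need be considered. This proves (15).

Condition on $(X,G)$ satisfying (15), and assume the row bound. Since $G$ is nonincreasing, a term of (14) that enters in row $i$ and leaves in row $j$ is at most
$$X_i+G_i+(j-i+1)b\theta-\lfloor(j-i)/d_0\rfloor b\theta^2.$$
This is below $M-b\theta^2/2$ unless $i\in J_0$ and $j<i+d_0$. Both quantities in (14) are $M+O(b\theta)$. Deleting the other terms therefore changes them by $O(e^{-cb\theta^2})$.

Keep only the rows in $J=J_0+\{0,\dots,d_0-1\}$, and regard them as $d\le d_0^2$ consecutive rows. All significant terms are unchanged. Any newly created term has $i\notin J_0$ or $j\ge i+d_0$ in the original labels, and obeys the same upper bound. So the $d$-row system computes both quantities in (14) up to $O(e^{-cb\theta^2})$.

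*Step 3: replacement.* For $z\in\mathbb R$ let $\phi(t)=(1+e^{-(t-z)/(b\theta^2)})^{-1}$. On $[M-b\theta^2,M+b\theta^2]$, the derivative $\phi'$ is comparable to $\phi'(M)$. Let $\tilde\phi$ agree with $\phi$ on this interval and be continuous and constant on each side of it.

Apply Proposition 5 to $f(v)=\tilde\phi(\max_{j\in J}[v_j+G_j])$, whose Lipschitz constant is $O(\phi'(M))$. Averaging over $(X,G)$ gives
$$|\mathbb E\phi(H_{l+1})-\mathbb E\phi(H_l)|\le C\theta b^{3-p}\,\mathbb E\phi'(M)+Cn^{-D}.$$
Since $\theta b^{3-p}=o(b\theta^2)$, the same comparability lets us absorb the first error in a shift:
$$\mathbb E\phi(H_{l+1})\le\mathbb E\phi(H_l+C\theta b^{3-p})+Cn^{-D}.$$
This also holds with $l$ and $l+1$ exchanged. As $z$ is arbitrary, the inequalities can be iterated over $l$. Comparing $\phi$ with indicators gives, for all $z$,
$$\mathbb P(H_\nu>z+e)\le\mathbb P(H_0>z)+Cn^{1-D},\qquad e=C\theta nb^{1-p}+b\theta^3\le Cs/\theta,$$
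and the reverse inequality.

By (F1), move $\mathsf{SU}$ next to $g$. The gaps of $g$ are at least $cb\theta^4$, so $\mathsf{SU}g=g+O_\prec(b\theta^3)$. We may therefore remove $\mathsf{SU}$. Since $D$ was arbitrary,
$$\langle x\mathsf T^\nu\mathsf A^\nu,g\rangle\simeq_{s\theta^{-1/2}}\langle x\mathsf B^\nu,g\rangle. \tag{16}$$

*Step 4: removing $\mathsf R$.* Let $V=Nq\theta^2=|\kappa|N/(2\theta)$. The number $M'$ of exponential columns in $\mathsf R^N$ satisfies $\sqrt{M'}=\sqrt{Nq}+O_\prec(1)$. Let $(\mathsf K,\lambda)$ be $(\mathsf W_V,0)$, or $(\mathsf R^N,\theta)$ with $M'\ge1$. By (F4),
$$\mathsf K(i,i+l)=2\sqrt{Vl}+\lambda l+O_\prec\big(\sqrt V(l+1)^{-1/6}+\lambda\sqrt{l+1}\big).$$
Put $l_*=V/\rho^2$ and $t=|\sqrt l-\sqrt{l_*}|$. Then
$$2\sqrt{Vl}-\rho(l-l_*)=2V/\rho-\rho t^2,\qquad|l-l_*|\le t^2+2t\sqrt{l_*}.$$
Also $\sqrt V(l+1)^{-1/6}\le C\rho(l_*^{1/3}+t)$, as one sees by separating $l\ge l_*/4$ from $l<l_*/4$. Since $\lambda+\Delta=o(\rho)$, maximizing over $l$ gives
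$$(\mathsf Kg)_i=g_{i+\lfloor l_*\rfloor}+\frac{2V}\rho+\lambda l_*+O_\prec\Big(\rho(1+l_*)^{1/3}+\frac{(\lambda+\Delta)^2l_*}\rho\Big). \tag{17}$$
The case $M'=0$ needs consideration only when $Nq\le\log^2n$, and then (17) is immediate.

As $l_*\le Ck/\theta$, the error in (17) is $O_\prec(s\theta^{-1/3})$. Moreover $\theta l_*=|\kappa|N/(2\rho^2)$.

If $\kappa\ge0$, the right side of (16) has the law of $\langle x\mathsf W_{N-V},\mathsf R^Ng\rangle$. By (17), we may replace $\mathsf R^Ng$ by $\mathsf W_Vg+\theta l_*$. This proves the claim.

If $\kappa<0$, (16) compares $\langle x\mathsf T^\nu,\mathsf R^Ng\rangle$ with $\langle x\mathsf W_N,\mathsf W_Vg\rangle$. Apply it to the translate $(g_{j-\lfloor l_*\rfloor})_j$ and use (17) on both sides. ∎

The computation of (17) also applies to $\mathsf W_N$ with $g_j=-\rho j$ and $\Delta$ replaced by zero. Together with Proposition 6, it gives
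$$\max_{j\ge0}[F(N,j)-\rho j]=\frac N\rho+\frac{\kappa N}{2\rho^2}+O_\prec\big(\sqrt m(N/m)^{1/3}+s\theta^{-1/4}\big). \tag{18}$$

## 7. The landscape limit for truncated weights

For endpoints with displacement $(N,K)$, set
$$\bar F=F-\frac N{\sqrt m}-\sqrt m\,K-\frac{\kappa N}{2m},\qquad\bar F^{\rm B}=F^{\rm B}-\frac N{\sqrt m}-\sqrt m\,K.$$
Both are superadditive. Call $(N,K)$ *central* if $|K-N/m|\le C(N/m)^{2/3}$. Put $h_0=\theta^{-1/4}$ and $e_0=s\theta^{-1/20}$.

**Lemma 7.** *If $(N,K)$ is central and $ch_0n\le N\le Ch_0n$, then $\bar F(N,K)\ge-e_0$ w.o.p. The same holds for $\bar F^{\rm B}$.*

**Proof.** The Brownian statement follows from (F4). Let $\hat F(N,K)=F(N,K)-\kappa K/2$ and $e=s\theta^{-1/15}$. Apply (18) with $\rho+\kappa/2$ in place of $\rho$. Since $n/\rho^3\le Ck/\sqrt m$, w.o.p.
$$\Big|\max_j[\hat F(N',j)-\rho j]-N'/\rho\Big|\le e. \tag{19}$$
By a union bound and monotonicity in $\rho$, this holds simultaneously for all $N'\le N$, all $\rho\in[\sqrt m/4,4\sqrt m]$, and all starting points in the rectangle.

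We steer towards the endpoint by repeated halving. Let $(N_1,K_1)$ be the remaining displacement, and put
$$\rho=\sqrt{N_1/K_1},\qquad t=(e\sqrt m/N_1)^{1/2}.$$
Suppose $\rho\in[\sqrt m/2,2\sqrt m]$ and $t\le t_0$, a small constant. Advance by $(N',j)$, where $N'=\lfloor N_1/2\rfloor$ and $j$ attains the maximum in (19).

Using (19) also at $\rho(1\pm t)$ shows that $|j-N'/\rho^2|\le CtK_1$. So the new remainder $(N_2,K_2)$ has $\sqrt{N_2/K_2}=\rho(1+O(t))$. It follows that $2\sqrt{N_2K_2}\ge N_2/\rho+\rho K_2-Ce$, and hence
$$\hat F(N',j)+2\sqrt{N_2K_2}\ge2\sqrt{N_1K_1}-Ce.$$

The values of $t$ grow geometrically. For small $t_0$, the slope $\rho$ therefore stays in $[\sqrt m/2,2\sqrt m]$ until $t>t_0$. At that point $N_1\le Ce\sqrt m$ and $K_1\le Ce/\sqrt m$, so $2\sqrt{N_1K_1}\le Ce$.

Finish by going right and then up. The vertical steps cost at most $CbK_1\le Ce$. By Bernstein's inequality, the horizontal steps cost $O_\prec(\sqrt{N_1}+b+nb^{1-p})$, which is at most $e$ w.o.p.

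Thus $\hat F(N,K)\ge2\sqrt{NK}-Ce\log n$. Centrality and (1) now give the lemma. ∎

Let $K_0=\lfloor h_0k\rfloor$ and $N_0=\lfloor mK_0\rfloor$, and take $2N_0\le N\le Cn$. Let $f,g$ be functions bounded by $Cs$ on sets of at most $C$ rows. Assume that $(N,j-i)$ is central for every $i$ in the domain of $f$ and every $j$ in the domain of $g$. Define
$$\Phi=\max_{i,j}\big[f_i+\bar F((0,i),(N,j))+g_j\big].$$
Let $\Phi_\pm^{\rm B}$ be the Brownian analogues, with all terminal points moved by $\pm(N_0,K_0)$.

**Lemma 8.** $\Phi_-^{\rm B}\lesssim_{2e_0}\Phi\lesssim_{2e_0}\Phi_+^{\rm B}$.

**Proof.** Set $\tilde g_l=\max_j[g_j-\Delta|l+K_0-j|]$ and
$$\tilde\Phi=\max_{i,l}\big[f_i+\bar F((0,i),(N-N_0,l))+\tilde g_l\big].$$
Proposition 6 with $\rho=\sqrt m$ gives $\tilde\Phi\simeq_{e_0}\tilde\Phi^{\rm B}$. Clearly $\tilde\Phi^{\rm B}\ge\Phi_-^{\rm B}$, and $\Phi_-^{\rm B}=O_\prec(s)$ by (F4). By (18), the maximum of $\bar F$ over terminal rows is also $O_\prec(s)$.

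The maximizing $l$ and its associated $j$ therefore satisfy
$$|l+K_0-j|=O_\prec(s/\Delta)=O_\prec(k^{2/3}\theta^{-1/4}).$$
This is w.o.p. below $K_0^{2/3}$, so $(N_0,j-l)$ is central. Lemma 7 and superadditivity give $\Phi\ge\tilde\Phi-e_0$ w.o.p. This proves the first inequality.

For the second, use $\tilde g_l=\max_j[g_j-\Delta|l-j|]$ in column $N$. Then $\Phi\le\tilde\Phi\simeq_{e_0}\tilde\Phi^{\rm B}$. The same argument gives $\tilde\Phi^{\rm B}\le\Phi_+^{\rm B}+e_0$ w.o.p. ∎

**Proposition 9.** *For truncated weights, $\mathcal L_n\to\mathcal L$ locally uniformly in law.*

**Proof.** For $z=(y,t)$ let $z^n=(\lfloor nt\rfloor,\lfloor kt-2yk^{2/3}\rfloor)$. Put $\mathcal M_n(z;z')=\bar F(z^n,z'^n)/s$. We have $(y,t)_n=(y,t+2yk^{-1/3})^n$. On compact sets, the centerings $\kappa K/2$ and $\kappa N/(2m)$ differ by $O(k^{2/3})=o(s)$. So it suffices to treat $\mathcal M_n$, and (F5) also holds in these coordinates.

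*Finite-dimensional distributions.* For finitely supported $f,g$, Lemma 8, (F5) and $h_0\to0$ give
$$\max_{x,y}[f(x)+\mathcal M_n(x,t;y,t')+g(y)]\xrightarrow d\max_{x,y}[f(x)+\mathcal L(x,t;y,t')+g(y)].$$
In particular $\mathcal M_n$ is tight at rational points. Let $\mathcal M$ be a subsequential limit there, and put
$$\mathcal K_{t,t'}f(y)=\max_x[f(x)+\mathcal M(x,t;y,t')],\qquad\mathcal K_{t,t}f=f.$$
Varying $g$ shows that, for $t<t'$, this function has the law of the KPZ fixed point on rational $y$. It therefore extends continuously to $\mathbb R$.

Disjoint closed time intervals use disjoint columns, which gives independence. Commutation with constants is clear, and the last condition in (F6) follows from superadditivity. By (F6), $\mathcal M$ has the law of $\mathcal L$ on rational points.

*Uniformity.* For central $(N,K)$ with $N=hn$ and $2h_0\le h\le1$, Lemma 8 and (F4) give
$$\mathbb P\big(\bar F(N,K)<-sh^{1/4}-2e_0\big)\le Ce^{-ch^{-1/12}}+n^{-3}\le Ch^3. \tag{20}$$
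Work in a bounded region, with grids $4^{-i}\mathbb Z\times8^{-i}\mathbb Z$. For $z=(y,t)$, choose a grid point $z_i^+$ within $4^{-i}$ of $y$ in space, with time in $[t+8^{-i},t+2\cdot8^{-i})$. Define $z_i^-$ symmetrically in the past.

Let $i_1$ be the largest integer with $8^{-i_1}\ge h_0$. For a fixed large $i_0$, follow the chain
$$z\to z_{i_1}^+\to z_{i_1-1}^+\to\dots\to z_{i_0}^+.$$
Lemma 7 controls the first link for all $z$. At level $i$ there are $O(32^i)$ possible links. By (20), each fails with probability $O(8^{-3i})$. The same applies to the chain from $z_{i_0}^-$ to $z$.

Hence, with probability $1-O(16^{-i_0})-o(1)$, both $\mathcal M_n(z;z_{i_0}^+)$ and $\mathcal M_n(z_{i_0}^-;z)$ are at least $-\delta$ for all $z$, where $\delta=C8^{-i_0/4}+o(1)$. On a given compact subset of $\mathbb R^4_\uparrow$, superadditivity then yields
$$\mathcal M_n(z_{i_0}^+;z_{i_0}'^-)-2\delta\le\mathcal M_n(z;z')\le\mathcal M_n(z_{i_0}^-;z_{i_0}'^+)+2\delta.$$
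The outer terms involve finitely many rational points. Let $n\to\infty$ and then $i_0\to\infty$, and use the continuity of $\mathcal L$. ∎

## 8. Proof of Theorem 1

Return to the original weights, and use two truncations.

* The *clipped* environment projects each weight onto $[-b,b]$.
* The *resampled* environment replaces each pair with $\mathcal Z_z>b$ by an independent pair conditioned on $\mathcal Z\le b$.

By Proposition 9, the corresponding fields $\mathcal L_n^{\rm cl}$ and $\mathcal L_n^{\rm re}$ each converge to $\mathcal L$ locally uniformly in law.

A compact set involves $O(nk)$ sites. By (H) and (1), with probability tending to one, none of their weights exceeds $b$. On that event $F\le F^{\rm cl}$.

The field $D_z=2\mathcal Z_z\mathbf 1\{\mathcal Z_z>b\}$ is independent of the resampled environment, and it bounds the changes in the weights. Let $R(u,v)$ be the mean of $\sum_{z\in\pi}D_z$ when $\pi$ follows the resampled polymer measure from $u$ to $v$. If $\beta=\infty$, use a resampled geodesic. Jensen's inequality, (4) and (1) give
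$$F\ge F^{\rm re}-R,\qquad\mathbb ER(u,v)\le Cnb^{1-p}=o(s).$$
Thus, with probability tending to one,
$$\mathcal L_n^{\rm re}-R/s\le\mathcal L_n\le\mathcal L_n^{\rm cl}. \tag{21}$$

Any joint subsequential limit of $(\mathcal L_n^{\rm re},\mathcal L_n^{\rm cl})$ consists of two ordered continuous fields with the same law. They are therefore equal. So $\mathcal L_n^{\rm cl}-\mathcal L_n^{\rm re}\to0$ locally uniformly in probability, and $\mathcal L_n^{\rm cl}-\mathcal L_n\to0$ in probability at each point.

This proves finite-dimensional convergence. Convergence on a countable dense set, together with the uniform upper bound in (21), gives hypograph convergence.

Finally suppose $a<3(p-2)/(p+6)$, which is equivalent to $(1+a)/p<1/2-a/6$. For some $\delta>0$, with probability tending to one, all relevant $D_z$ are at most $sn^{-\delta}$. Define $R'$ using $D_z\wedge sn^{-\delta}$, and let $\lambda=n^\delta/s$. By Jensen's inequality and independence,
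$$\mathbb Ee^{\lambda R'(u,v)}\le\exp(Cn\lambda\,\mathbb ED_0)=\exp(o(n^\delta)).$$
Markov's inequality and a union bound over endpoints show that $\max_{u,v}R'(u,v)/s\to0$ in probability. Hence (21) gives locally uniform convergence. ∎

Corollary 2 is the case $p=4$, evaluated at $(0,0;0,1)$.
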